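\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\X}{\mathbf{X}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SA}{SA}
\DeclareMathOperator{\PCSP}{PCSP}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prop*}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{The Sherali-Adams Hierarchy\\ for Approximate Graph Colouring through Rapid Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove upper bounds on the chromatic number of the graphs that the Sherali-Adams linear programming hierarchy accepts as $c$-colourable. If polylogarithmically many levels accept an $n$-vertex graph, then it can be coloured with $O(n^{1-1/(\lfloor\log_2 c\rfloor+1)+\varepsilon})$ colours. If $O(c^3)$ levels accept it, then $n^{1-\Omega(1/\sqrt c)}$ colours suffice. Both colourings are obtained by deterministic rounding. For comparison, the bound of Karger, Motwani, and Sudan, which uses semidefinite programming, is $\tilde O(n^{1-3/(c+1)})$.

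The main tool is the fact that every sufficiently dense graph has a large induced subgraph on which the random walk mixes, in a weak sense, within $O(\log\log n)$ steps. We also show that the exponent $1/\log c$ is a threshold: improving it by any unbounded factor would give $n^\varepsilon$ colours for all $c$ and all $\varepsilon>0$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

How much can a linear program tell about the chromatic number of a graph? A convenient setting for this question is that of \emph{promise constraint satisfaction problems} ($\PCSP$s)~\cite{BBKO21}, where one is given an instance that is satisfiable in a strong sense and is asked to satisfy it in a weak sense. The oldest example is \emph{approximate graph colouring}~\cite{GJ76}: given a $c$-colourable graph, colour it with $d\ge c$ colours. Writing $\K_p$ for the clique on $p$ vertices, this is $\PCSP(\K_c,\K_d)$.

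For constant $d$, the picture is now complete. Ciardo and \v{Z}ivn\'y~\cite{CZ22} proved that no constant level of the Sherali-Adams hierarchy~\cite{SA90} solves $\PCSP(\K_c,\K_d)$ when $3\le c\le d$. NP-hardness has since been obtained from the $4$-to-$1$ theorem of Fei, Minzer, and Wang~\cite{FMW26} through the reduction in~\cite{GS20}; see also~\cite{OAI26}. The remaining question is how fast $d$ has to grow with the number $n$ of vertices.

On the algorithmic side, Wigderson~\cite{Wig83} showed that $O(n^{1-1/(c-1)})$ colours suffice. Karger, Motwani, and Sudan~\cite{KMS98} reached $\tilde O(n^{1-3/(c+1)})$ by rounding a semidefinite program, and Alon and Kahale~\cite{AK98} proved the corresponding bound for independent sets. The refinement in~\cite{HNZ02} also has an exponent of the form $1-\Theta(1/c)$. We are not aware of a published bound for the Sherali-Adams hierarchy whose exponent improves on Wigderson's. This paper is about the following question:

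\medskip
\emph{If a low level of Sherali-Adams accepts a graph as $c$-colourable, how large can its chromatic number be?}

\paragraph{Contributions}
We show that, for large $c$, linear programming alone does much better than the bounds above.

\medskip\noindent\textbf{(1) Polylogarithmic levels}
If $(\log n)^{O(1)}$ levels accept, the chromatic number is at most $n^{1-\Omega(1/\log c)}$ (Theorem~\ref{thm:polylog}). The exponent is smaller than that of~\cite{KMS98} for every $c\ge12$. The rounding also applies to the independent set problem, and it runs in deterministic quasi-polynomial time.

\medskip\noindent\textbf{(2) Constant levels}
If $O(c^3)$ levels accept, the chromatic number is at most $n^{1-\Omega(1/\sqrt c)}$ (Theorem~\ref{thm:const}). Thus, for large $c$, a linear program of polynomial size gives a better guarantee than~\cite{KMS98,AK98,HNZ02}.

\medskip\noindent\textbf{(3) A threshold}
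Replacing $\Omega(1/\log c)$ with $\omega(1/\log c)$ in the independent set version of~\textbf{(1)} would imply that polylogarithmic levels solve $c$ vs.\ $n^\varepsilon$ colouring for all $c$ and $\varepsilon>0$ (Proposition~\ref{prop:threshold}).

\medskip
We do not cross this threshold. In particular, we do not obtain $n^\varepsilon$ colours, and we do not improve the known bounds for small $c$.

\paragraph{Organisation}
Section~\ref{sec:prelims} fixes the notation. Section~\ref{sec:overview} states the results and explains the ideas. The mixing statement is proved in Section~\ref{sec:mixing}, and the two main theorems in Sections~\ref{sec:polylog} and~\ref{sec:const}. Section~\ref{sec:threshold} is devoted to the threshold. Two standard facts are proved in Appendix~\ref{app}.

\paragraph{Related work}
The closest work is due to O'Donnell and Schramm~\cite{OS19} and to Hopkins, Schramm, and Trevisan~\cite{HST20}. They showed that Sherali-Adams can transport correlations along random walks, and used this for Max-Cut, respectively on graphs with small nontrivial eigenvalues and with $n^{\alpha}$ levels on all graphs. Our Lemma~\ref{lem:star} is a simple version of their argument. Removing global correlation by conditioning comes from~\cite{BRS11,RT12}, and Arora and Ge~\cite{AG11} applied it to colour graphs of low threshold rank.

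Subgraphs maximising $e(W)/|W|^{1+\theta}$ were studied by Tomon~\cite{Tom22}, who observed that they have large minimum degree and expand well. Our way of passing from expansion to a mixing bound is a discrete form of the classical iteration that derives $L^\infty$ bounds from hypercontractive ones~\cite{Mos61,DS84}. The use of second neighbourhoods in Section~\ref{sec:const} goes back to Blum~\cite{Blu94}. Section~\ref{sec:threshold} adapts the randomised graph product of Berman and Schnitger~\cite{BS92}.

For recent progress on $c=3$, see~\cite{BHL26,MM26}. For constant-size templates, a minion characterisation of the Sherali-Adams hierarchy was given by Barto, Hadek, and Zhuk~\cite{BHZ26}.

\section{Preliminaries}
\label{sec:prelims}

The symbols $\log$ and $\ln$ denote the binary and the natural logarithm. The number of colours $c$ and all accuracy parameters are constants, on which asymptotic notation may depend. In the expressions $\Omega(1/\log c)$, $\Omega(1/\sqrt c)$, and $O(c^3)$ the implied constants are absolute.

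\paragraph{Graphs}
Throughout, $\X$ is a simple undirected graph on a set $X$ of $n$ vertices. For $S\subseteq X$, we let $e(S)$ be the number of edges inside $S$. For $L,R\subseteq X$, not necessarily disjoint, $e(L,R)$ is the number of ordered pairs in $L\times R$ that are adjacent.

If $W\subseteq X$ induces a subgraph without isolated vertices, the \emph{walk on $W$} moves to a uniformly random neighbour in $W$. We write $P$ for its transition matrix, $\pi(u)=\deg_W(u)/2e(W)$ for its stationary distribution, and $(u_0,u_1,\dots)$ for the walk started from $\pi$. By reversibility, if a vertex has density $f$ with respect to $\pi$, then the next vertex has density $Pf$.

\paragraph{Sherali-Adams LP hierarchy}
For $k\ge2$, we say that $\SA^k(\X,\K_c)$ \emph{accepts} if there are probability distributions $\lambda_S$ on the maps $S\to\{1,\dots,c\}$, one for each $S\subseteq X$ with $|S|\le k$, that agree on common subsets and never give the two ends of an edge the same colour. This is the definition used in~\cite{CZ22}, specialised to cliques. It is a linear program of size $n^{O(k)}$. We mostly work with its analogue for independent sets.

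\begin{defn}
Let $k\ge2$. A \emph{$k$-local distribution} $\mu$ on $\X$ consists of a distribution $\mu_S$ of Boolean variables $(x_u)_{u\in S}$ for each $S\subseteq X$ with $|S|\le k$, such that these distributions agree on common subsets and $x_ux_v=0$ almost surely for every edge $uv$.
\end{defn}

We call $m(u)=\E x_u$ the \emph{marginal} of $u$, and set $y_u=x_u-m(u)$ and $\Cov(u,v)=\E y_uy_v$. Thus $|\Cov(u,v)|\le1/4$, also when $u=v$. For every edge $uv$,
\begin{equation}
\label{eq:edge}
m(u)+m(v)\le1\qquad\text{and}\qquad\Cov(u,v)=-m(u)m(v).
\end{equation}
In particular, the vertices of marginal greater than $1/2$ form an independent set.

Given a random tuple $(z_1,\dots,z_k)$ of vertices, we can first draw the tuple and then draw the variables from $\mu_{\{z_1,\dots,z_k\}}$. In this experiment the $y_{z_i}$ are genuine random variables, and $\E y_{z_i}y_{z_j}=\E\Cov(z_i,z_j)$. This is the only form of positive semidefiniteness that we use.

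\paragraph{Conditioning}
Let $k\ge3$. Conditioning a $k$-local distribution on a value of $x_w$ of positive probability gives a $(k-1)$-local distribution. Conditioning on $x_w=1$ yields the marginals
\begin{equation}
\label{eq:cond}
m'(u)=m(u)+\frac{\Cov(w,u)}{m(w)}.
\end{equation}
If the value of $x_w$ is instead drawn from $\mu$, then every marginal is preserved in expectation. By the law of total variance, $\Var x_u$ decreases in expectation by $\Cov(w,u)^2/\Var x_w$ (by $0$ if $x_w$ is constant), which is at least $4\Cov(w,u)^2$.

\section{Overview of Results and Techniques}
\label{sec:overview}

Our two main results differ in the number of levels and in the exponent.

\begin{thm}
\label{thm:polylog}
Let $c\ge2$ be an integer and let $0<\gamma<1/(\lfloor\log c\rfloor+1)$. There is a constant $C$ such that the following holds for all large $n$, with $k=\lceil(\log n)^C\rceil$.
\begin{enumerate}
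\item[$(i)$] If $\X$ has a $k$-local distribution with average marginal at least $1/c$, then $\X$ has an independent set of size at least $n^\gamma$.
\item[$(ii)$] If $\SA^k(\X,\K_c)$ accepts, then $\X$ can be coloured with $O(n^{1-\gamma})$ colours.
\end{enumerate}
The independent set and the colouring can be found deterministically in time $n^{O(k)}$.
\end{thm}

\begin{thm}
\label{thm:const}
For every integer $c\ge2$, the conclusions of Theorem~\ref{thm:polylog} also hold with $k=2000c^3$ and $\gamma=1/(250\sqrt c)$.
\end{thm}

We have not optimised the constants in Theorem~\ref{thm:const}. Part~$(i)$ applies to every graph with an independent set of size $n/c$. In both theorems, part~$(ii)$ follows from part~$(i)$ by Lemma~\ref{lem:colour} in Appendix~\ref{app}.

Suppose that we are looking for an independent set of size $s=n^\gamma$. Unless the greedy algorithm finds one, every large set $U$ that we meet spans at least $|U|^2/4s$ edges (Lemma~\ref{lem:greedy}). Our plan is to use these edges to \emph{double} the marginals on a subset of $U$ of relative size roughly $1/s$. After $\lfloor\log c\rfloor$ rounds, the marginals exceed $1/2$ and the surviving vertices are independent. Balancing $s$ against $n/s^{\lfloor\log c\rfloor}$ gives the exponent in Theorem~\ref{thm:polylog}.

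The marginals double if we can make the two ends of a typical edge nearly uncorrelated. Indeed, by~\eqref{eq:edge}, one of the two marginals must then be close to $0$, while conditioning preserves their sum in expectation. Conditioning, however, only removes the correlation between \emph{independently chosen} vertices. To reach the edges, we need the random walk to mix. This is also where the number of levels is decided: following a correlation for $T$ steps costs $2^{O(T)}$ levels. A mixing time of order $\log n$ would need polynomially many levels. The next result shows that $O(\log\log n)$ steps are enough, once we pass to a suitable subgraph and ask only for an upper bound on the distribution of the endpoint.

\begin{prop}
\label{prop:mixing}
Let $\theta\in(0,1/2]$ be rational, let $K\ge2^{12/\theta}$ be an integer, and let $T$ be the least power of two with $T\ge\max\{2,(4/\theta)\ln\log(2n)\}$. Given a nonempty $U\subseteq X$ with $e(U)\ge|U|^2/4s$, one can find in polynomial time a set $W\subseteq U$, inducing a subgraph without isolated vertices, whose walk satisfies:
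\begin{enumerate}
\item[$(a)$] $\pi(u)\le(2s)^{1/(1-\theta)}/|U|$ for all $u\in W$;
\item[$(b)$] $\E\,h(u_0,u_T)\le K\,\E_{u,v\sim\pi}h(u,v)+30\,TK^{-\theta/2}$ for all $h:W\times W\to[0,1]$, where $u$ and $v$ are independent.
\end{enumerate}
\end{prop}

\begin{example}
Let $U$ induce $s$ disjoint cliques of equal size. The walk never leaves its clique, so~$(b)$ forces $\pi$ to be concentrated on a number of cliques that is small compared with $s$, unless $K$ is comparable to $s$. This is why a loss of about $s$ appears in~$(a)$.
\end{example}

With constantly many levels, we can only afford walks of constant length. In Section~\ref{sec:const}, we pass to a pair of sets in which second neighbourhoods are almost as large as the sets themselves. Conditioning on one vertex then raises marginals of size $a$ by $\Omega(a^2)$ on its second neighbourhood. We repeat this $O(1/a)$ times. Making each second neighbourhood have relative size $s^{-O(\tau)}$ costs a factor $s^{O(1/\tau)}$ in total, and the choice $\tau\approx\sqrt a$ balances the two losses.

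\section{Rapidly mixing subgraphs}
\label{sec:mixing}

In this section we prove Proposition~\ref{prop:mixing}. Call a nonempty set $S\subseteq W$ an \emph{improvement} of $W$ if $e(S)/|S|^{1+\theta}>e(W)/|W|^{1+\theta}$. If $S$ is not an improvement, then
\begin{equation}
\label{eq:max}
\frac{e(S)}{e(W)}\le\left(\frac{|S|}{|W|}\right)^{1+\theta}.
\end{equation}
The argument uses~\eqref{eq:max} only for polynomially many sets, all of which are computable from $W$. We start with $W=U$ and test these sets in the order in which they appear below. Whenever one of them is an improvement, we replace $W$ with it and start again. Since $W$ shrinks each time, there are at most $n$ restarts. We may therefore assume~\eqref{eq:max} for every set that we use, and also that
\begin{equation}
\label{eq:potential}
\frac{e(W)}{|W|^{1+\theta}}\ge\frac{|U|^{1-\theta}}{4s}.
\end{equation}

Applying~\eqref{eq:max} to $S=W\setminus\{u\}$ gives $e(W)-\deg_W(u)\le e(W)(1-1/|W|)$. Hence there are no isolated vertices, and $\pi(u)\ge1/2|W|$. For the other test sets, \eqref{eq:max} then yields
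\begin{equation}
\label{eq:sse}
\Pr[u_0\in S,\ u_1\in S]\le(2\pi(S))^{1+\theta}.
\end{equation}

The next lemma says that one step of the walk lowers the logarithm of the maximum density by a constant factor, after discarding a small amount of mass.

\begin{lem}
\label{lem:step}
Let $M\ge1$, let $f:W\to[0,M]$ satisfy $\E_\pi f\le1$, and let $M'=\lceil M^{1-\theta/3}\rceil$. Put $A=\{f>M'/2\}$ and $B=\{Pf>M'\}$. If~\eqref{eq:sse} holds for $S=A\cup B$, then
\[
\E_\pi[\one_B\,Pf]\le30M^{-\theta/2}.
\]
\end{lem}

\begin{proof}
By Markov's inequality, $\pi(S)\le3/M'$. From $f\le M'/2+M\one_A$ we get $Pf\le M'/2+M\,P\one_A$. On $B$ we have $M'/2\le Pf/2$, and so $Pf\le2M\,P\one_A$ there. Therefore,
\[
\E_\pi[\one_B\,Pf]\le2M\Pr[u_0\in B,\ u_1\in A]\le2M\left(\frac6{M'}\right)^{1+\theta}\le2\cdot6^{3/2}M^{1-(1-\theta/3)(1+\theta)}.
\]
The last exponent equals $-2\theta/3+\theta^2/3$, which is at most $-\theta/2$, and $2\cdot6^{3/2}<30$.
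\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mixing}]
Since $e(W)\le|W|^2/2$, inequality~\eqref{eq:potential} gives $|W|\ge|U|(2s)^{-1/(1-\theta)}$. Using~\eqref{eq:potential} again,
\[
\pi(u)\le\frac{|W|}{2e(W)}\le\frac{2s}{|U|^{1-\theta}|W|^\theta}\le\frac{(2s)^{1/(1-\theta)}}{|U|},
\]
which is~$(a)$.

For~$(b)$, fix $w\in W$. Let $f_0=\one_{\{w\}}/\pi(w)$ and $M_0=2n$, so that $f_0\le M_0$. As long as $M_t>K$, define
\[
M_{t+1}=\lceil M_t^{1-\theta/3}\rceil,\qquad f_{t+1}=Pf_t\cdot\one_{\{Pf_t\le M_{t+1}\}}.
\]
The remaining test sets are those required by Lemma~\ref{lem:step} for the pairs $(f_t,M_t)$, over all $w$ and $t$. Since $M_t^{\theta/12}\ge2$, we have $M_{t+1}\le2M_t^{1-\theta/3}\le M_t^{1-\theta/4}$. As $(1-\theta/4)^T\log(2n)\le1$, the process stops at some time $t^*\le T$.

By induction, $0\le f_t\le P^tf_0$ and $f_t\le M_t$. By Lemma~\ref{lem:step}, each step discards mass at most $30K^{-\theta/2}$. Hence $g=P^{T-t^*}f_{t^*}$ satisfies
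\[
0\le g\le P^Tf_0,\qquad g\le K,\qquad\E_\pi g\ge1-30\,TK^{-\theta/2}.
\]
Given $u_0=w$, the vertex $u_T$ has density $P^Tf_0$. It follows that
\[
\E[h(w,u_T)\mid u_0=w]\le K\,\E_{v\sim\pi}h(w,v)+30\,TK^{-\theta/2}.
\]
Averaging over $w\sim\pi$ proves~$(b)$.
\end{proof}

\section{Polylogarithmic levels}
\label{sec:polylog}

We first show that a correlation across edges survives along the walk. Fix a set $W$ with its walk and a local distribution $\mu$, and put $\Gamma_t=\E\Cov(u_0,u_t)$.

\begin{lem}
\label{lem:star}
If $\mu$ is $(b+1)$-local, then $\Gamma_{2t}\ge4\Gamma_t^2-1/b$ for every $t\ge1$.
\end{lem}

\begin{proof}
Draw $u\sim\pi$, and then draw $v_1,\dots,v_b$ independently from $P^t(u,\cdot)$. Let $Y=y_u$ and $Z=\frac1b\sum_iy_{v_i}$. Then $\E YZ=\Gamma_t$ and $\E Y^2\le1/4$. For $i\ne j$, the pair $(v_i,v_j)$ is distributed as $(u_0,u_{2t})$. Hence
\[
\E Z^2\le\frac1{4b}+\Big(1-\frac1b\Big)\Gamma_{2t}\le\Gamma_{2t}+\frac1{2b}.
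\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We can now prove the doubling step.

\begin{prop}
\label{prop:double}
Let $a,\theta\in(0,1/2]$ and $\eta\in(0,1)$ be rational constants. There is an integer $\ell=(\log n)^{O(1)}$ with the following property. Let $\mu$ be a $k$-local distribution with $k\ge2\ell$, and let $U$ be a nonempty set with $m\ge a$ on $U$ and $e(U)\ge|U|^2/4s$. Then one can find, in time $n^{O(k)}$, a conditioning of $\mu$ on at most $\ell$ variables and a set $U'\subseteq U$ on which the new marginals are at least $(2-\eta)a$, such that
\[
|U'|\ge\frac{\eta a}4\,(2s)^{-1/(1-\theta)}\,|U|.
\]
\end{prop}

\begin{proof}
Let $T=O(\log\log n)$ be as in Proposition~\ref{prop:mixing}, and set
\[
\beta=\frac{\eta^2a^2}8,\qquad b=\lceil\beta^{-T}\rceil,\qquad K=\big\lceil(60\,T\beta^{-T})^{2/\theta}\big\rceil,\qquad\zeta=\frac{\beta^T}{2K},\qquad q=\Big\lceil\frac1{\beta\zeta^2}\Big\rceil.
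\]
Then $K\ge2^{12/\theta}$, and $\ell=\max\{q,b+1\}$ is polylogarithmic in $n$. Let $W$ be the set given by Proposition~\ref{prop:mixing}. For a local distribution $\rho$ with marginals $m_\rho$, write
\[
D(\rho)=\E[m_\rho(u_0)m_\rho(u_1)].
\]

We claim that every $(b+1)$-local distribution $\rho$ satisfies
\begin{equation}
\label{eq:localglobal}
D(\rho)\ge\beta\quad\Longrightarrow\quad\E_{u,v\sim\pi}|\Cov_\rho(u,v)|\ge\zeta.
\end{equation}
By~\eqref{eq:edge}, $|\Gamma_1|=D(\rho)\ge\beta$. If $|\Gamma_t|\ge\beta^t$ and $2t\le T$, then Lemma~\ref{lem:star} gives $\Gamma_{2t}\ge4\beta^{2t}-\beta^T\ge\beta^{2t}$. Since $T$ is a power of two, $\Gamma_T\ge\beta^T$. Now apply part~$(b)$ of Proposition~\ref{prop:mixing} to $h=|\Cov_\rho|$. Its error term is at most $\beta^T/2$, and~\eqref{eq:localglobal} follows.

Draw $w_1,\dots,w_q$ independently from $\pi$, and draw their values from $\mu$. Let $\mu_i$ be $\mu$ conditioned on the first $i$ values; it is $(b+1)$-local. The quantity $\E_{u\sim\pi}\Var x_u$ lies in $[0,1/4]$. By~\eqref{eq:localglobal} and the variance decrement of Section~\ref{sec:prelims}, passing from $\mu_i$ to $\mu_{i+1}$ lowers its expectation by at least $4\zeta^2\Pr[D(\mu_i)\ge\beta]$. Hence, for some $i<q$,
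\[
\Pr[D(\mu_i)\ge\beta]\le\frac1{16\zeta^2q}\le\beta,\qquad\text{and so}\qquad\E D(\mu_i)\le2\beta.
\]

Let $m'$ be the marginals of $\mu_i$, and let $U'=\{u\in W:m'(u)\ge(2-\eta)a\}$. For every edge $uv$ inside $W$,
\[
m'(u)+m'(v)\le(2-\eta)a+\sqrt{m'(u)m'(v)}+\one_{U'}(u)+\one_{U'}(v).
\]
Indeed, the left-hand side is at most $1$, and the smaller of the two marginals is at most their geometric mean. Take expectations over the edge $(u_0,u_1)$ and over the conditioning. Marginals are preserved in expectation, so
\[
2a\le(2-\eta)a+\sqrt{2\beta}+2\,\E\pi(U').
\]
Since $\sqrt{2\beta}=\eta a/2$, some outcome has $\pi(U')\ge\eta a/4$. Part~$(a)$ of Proposition~\ref{prop:mixing} turns this into the required bound on $|U'|$. We find such an outcome by trying all conditionings on fewer than $q$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
By Lemma~\ref{lem:colour}, it suffices to prove~$(i)$. A local distribution as in~$(i)$, if one exists, can be found by linear programming.

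Let $j=\lfloor\log c\rfloor$, so that $2^j>c/2$. Choose rationals $\eta\in(0,1)$ and $\theta\in(0,1/2]$ with
\[
(1-\eta)(2-\eta)^j>\frac c2\qquad\text{and}\qquad1-\frac{j\gamma}{1-\theta}>\gamma.
\]
Put $s=\lceil n^\gamma\rceil$ and $a_i=(1-\eta)(2-\eta)^i/c$. As the average marginal is at least $1/c$, the set $U_0=\{u:m(u)\ge a_0\}$ has at least $\eta n/c$ elements.

Suppose that, for some $i\le j$, we have a conditioning of the original distribution whose marginals are at least $a_i$ on a set $U_i$ of size $\Omega(n^{1-i\gamma/(1-\theta)})$. For large $n$, we have $|U_i|\ge2s$. If $a_i>1/2$, then $U_i$ is independent and we are done. This is the case when $i=j$. Otherwise, Lemma~\ref{lem:greedy} either finds an independent set of size $s$ or shows that $e(U_i)\ge|U_i|^2/4s$. In the latter case, Proposition~\ref{prop:double} provides $U_{i+1}$.

We use Proposition~\ref{prop:double} at most $j$ times. Hence $(j+1)\ell$ levels suffice, where $\ell$ is the largest of the values that it supplies.
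\end{proof}

\section{Constant levels}
\label{sec:const}

In this section we replace Proposition~\ref{prop:double} with the following statement.

\begin{prop}
\label{prop:increment}
Let $a\in(0,1/2]$ be a rational constant, and put $b=\lceil100/a^3\rceil$ and $I=\lceil3/a\rceil$. Let $\mu$ be $k$-local with $k\ge2b+2+I$, and let $U$ be a nonempty set with $m\ge a$ on $U$ and $e(U)\ge|U|^2/4s$, where $s\ge1$. Then one can find, in time $n^{O(k)}$, a conditioning of $\mu$ on at most $I$ variables and a set $U'\subseteq U$ on which the new marginals are at least $1.1a$, such that $|U'|=\Omega(s^{-7/\sqrt a}\,|U|)$.
\end{prop}

We fix the parameters
\[
\delta=\frac{a^2}{100},\qquad\rho=9\delta,\qquad\tau=\frac1{\lceil2/\sqrt a\rceil},\qquad J=\big(\lfloor1/\delta\rfloor+1\big)^2,\qquad\kappa=\frac\rho{8J},
\]
\[
p_*=\frac{\kappa^I}{2sJ},\qquad M=\big\lceil(8/\rho)^2p_*^{-2\tau}\big\rceil=O(s^{2\tau}).
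\]
The \emph{class} of a vertex is its marginal rounded down to a multiple of $\delta$. There are $J$ possible pairs of classes.

\begin{defn}
A \emph{frame} consists of a local distribution and two sets $L,R\subseteq U$ with $e(L,R)>0$, such that all vertices of $L$ have the same class $a_L$ and all vertices of $R$ have the same class $a_R$. It is \emph{final} if $\max\{a_L,a_R\}\ge1.1a$. Its \emph{size}, \emph{density}, and \emph{potential} are
\[
e=e(L,R),\qquad p=\frac e{|L||R|},\qquad\Phi=\frac e{(|L||R|)^{1-\tau}}=p^{1-\tau}e^\tau.
\]
\end{defn}

We view a frame as a bipartite graph between disjoint copies of $L$ and $R$, and degrees refer to this graph. Let $\nu$ be the uniform distribution on its edges $(u,v)\in L\times R$, with marginals $\pi_L$ and $\pi_R$. When there are no isolated vertices, let $P$ be the transition matrix of its walk. For $w,u\in L$, put $f_w(u)=P^2(w,u)/\pi_L(u)$, and define $f_w$ symmetrically for $w\in R$.

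The first lemma makes second neighbourhoods large.

\begin{lem}
\label{lem:polish}
Given a frame with $p\ge p_*$, one can shrink $L$ and $R$ in polynomial time, without decreasing $p$ or $\Phi$, so that the following statements and their counterparts for $R$ hold:
\begin{enumerate}
\item[$(a)$] $\deg(u)\ge e/2|L|$ for every $u\in L$;
\item[$(b)$] $P^2(w,\{u:f_w(u)>M\})\le\rho/2$ for every $w\in L$.
\end{enumerate}
\end{lem}

\begin{proof}
As in Section~\ref{sec:mixing}, we test the pairs $A\subseteq L$, $B\subseteq R$ that appear below, and move to any of them that has larger potential. Such a move increases $\Phi$ and does not increase $e$, so it increases $p$. After at most $2n$ moves, every tested pair satisfies
\begin{equation}
\label{eq:rect}
e(A,B)\le e\cdot\left(\frac{|A||B|}{|L||R|}\right)^{1-\tau}.
\end{equation}

Taking $A=L\setminus\{u\}$ and $B=R$ gives $\deg(u)\ge e\,(1-(1-1/|L|)^{1-\tau})\ge(1-\tau)e/|L|$. This proves~$(a)$.

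For~$(b)$, let $A=\{u\in L:f_w(u)>M\}$, and let $B$ be the set of neighbours of $w$ in $R$. By~$(a)$, we have $|A|/|L|\le2\pi_L(A)\le2/M$ and $|B|\ge p|R|/2$. Using~$(a)$ for $R$ and then~\eqref{eq:rect},
\[
P^2(w,A)\le\frac1{|B|}\cdot\frac{2|R|}e\,e(A,B)\le2\left(\frac{|R|}{|B|}\right)^{\tau}\left(\frac{|A|}{|L|}\right)^{1-\tau}\le4p^{-\tau}M^{\tau-1}\le4p_*^{-\tau}M^{-1/2}\le\frac\rho2.\qedhere
\]
\end{proof}

The second lemma finds a vertex on which it is profitable to condition.

\begin{lem}
\label{lem:root}
Consider a frame that is not final, has no isolated vertices, satisfies $a_L+a_R\ge2a-2\delta$, and whose distribution is $(2b+2)$-local. After possibly exchanging $L$ and $R$, there is $w\in L$ with the following property. Let $m'$ be the marginals after conditioning on $x_w=1$, and draw $u\sim P^2(w,\cdot)$ and $v\sim P(u,\cdot)$. Then, with probability at least $\rho$,
\begin{equation}
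\label{eq:good}
m'(u)\ge1.11a\qquad\text{or}\qquad m'(u)+m'(v)\ge a_L+a_R+\rho.
\end{equation}
\end{lem}

\begin{proof}
Since $\delta\le0.005a$, the assumptions give $0.89a\le m\le1.11a$ on $L\cup R$. Consider the expected covariance between the two ends of a stationary walk in the frame. Call it $\sigma_1$ for length one and $\sigma_3$ for length three. For length two, call it $\sigma_L$ or $\sigma_R$, according to the side on which the walk starts. By~\eqref{eq:edge}, $\sigma_1\le-0.79a^2$.

Suppose first that $\max\{\sigma_L,\sigma_R\}\ge0.3a^2$, say $\sigma_L\ge0.3a^2$. Choose $w\in L$ with $\E_u\Cov(w,u)\ge0.3a^2$. By~\eqref{eq:cond},
\[
\E m'(u)\ge0.89a+\frac{0.3a^2}{1.11a}\ge1.16a.
\]
As $m'\le1$, we have $m'(u)\ge1.11a$ with probability at least $0.05a\ge\rho$.

Suppose now that $\sigma_L,\sigma_R<0.3a^2$. Draw an edge $(\bar u,\bar v)\sim\nu$. Then draw independently $b$ random neighbours $v_1,\dots,v_b\in R$ of $\bar u$ and $b$ random neighbours $u_1,\dots,u_b\in L$ of $\bar v$. Put
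\[
Y=y_{\bar u}+y_{\bar v},\qquad Z=\frac1b\sum_{i=1}^b(y_{u_i}+y_{v_i}).
\]
Expanding as in Lemma~\ref{lem:star}, we obtain
\[
\E YZ=2\sigma_1+\sigma_L+\sigma_R\le-0.98a^2,\qquad\E Y^2\le2.3a,\qquad\E Z^2\le\sigma_L+\sigma_R+2\sigma_3+\frac1b.
\]
The Cauchy--Schwarz inequality gives $\E Z^2\ge0.41a^3$. Since $1/b\le0.01a^3$, we may assume that $\sigma_L+\sigma_3\ge0.2a^3$. Choose $w\in L$ with $\E_{u,v}[\Cov(w,u)+\Cov(w,v)]\ge0.2a^3$. By~\eqref{eq:cond},
\[
\E[m'(u)+m'(v)]\ge a_L+a_R+\frac{0.2a^3}{1.11a}\ge a_L+a_R+2\rho.
\]
As $m'(u)+m'(v)\le1$, the second alternative in~\eqref{eq:good} has probability at least $\rho$.
\end{proof}

The third lemma turns this gain into a new frame. It matters that the density drops by a constant factor only.

\begin{lem}
\label{lem:move}
Consider a frame that satisfies the assumptions of Lemma~\ref{lem:root} and the conclusions of Lemma~\ref{lem:polish}. By conditioning on one variable, one obtains a frame with sets $L',R'$ such that
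\[
p'\ge\kappa p,\qquad\Phi'\ge\kappa M^{-\tau}\Phi,
\]
and which either is final or satisfies $a_{L'}+a_{R'}\ge a_L+a_R+7\delta$.
\end{lem}

\begin{proof}
Take $w$ from Lemma~\ref{lem:root}, and call an edge $(u,v)\in L\times R$ \emph{good} if it satisfies~\eqref{eq:good}. The random edge in that lemma has density $f_w(u)$ with respect to $\nu$. For $z\in[0,M)$, let
\[
L_z=\{u\in L:z<f_w(u)\le M\},\qquad g(z)=\nu\big(\text{good edges }(u,v)\text{ with }u\in L_z\big).
\]
By Lemma~\ref{lem:root} and part~$(b)$ of Lemma~\ref{lem:polish}, $\int_0^Mg(z)\,dz\ge\rho/2$. Moreover, $\int_0^M(\pi_L(L_z)+1/M)\,dz\le2$. Hence some $z$ satisfies
\[
g(z)\ge\frac\rho4\Big(\pi_L(L_z)+\frac1M\Big).
\]

Partition $L_z$ and $R$ into classes according to the new marginals $m'$. Some pair of parts $L',R'$ spans at least $g(z)e/J$ good edges. Part~$(a)$ of Lemma~\ref{lem:polish} gives $|L'|\le|L_z|\le2\pi_L(L_z)|L|$. Therefore $p'\ge\kappa p$ and $e'\ge\kappa e/M$, and the bound on $\Phi'=(p')^{1-\tau}(e')^\tau$ follows.

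Finally, the new frame contains a good edge. In the first alternative of~\eqref{eq:good}, we get $a_{L'}\ge1.11a-\delta\ge1.1a$. In the second, we get $a_{L'}+a_{R'}\ge a_L+a_R+\rho-2\delta=a_L+a_R+7\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:increment}]
We have $e(U,U)\ge|U|^2/2s$. Splitting $U$ into classes, we find a frame with
\[
e_0\ge\frac{|U|^2}{2sJ},\qquad p_0\ge\frac1{2sJ},\qquad a_L+a_R\ge2a-2\delta.
\]
Apply Lemmas~\ref{lem:polish} and~\ref{lem:move} alternately until the frame is final. After $i\le I$ rounds, the density is at least $\kappa^ip_0\ge p_*$, so the lemmas remain applicable. If no final frame has appeared earlier, then after $I$ rounds
\[
a_L+a_R\ge2a-2\delta+7\delta I\ge2.2a,
\]
so the frame is final. Each round can be carried out by trying both sides, all $w$, all sets $L_z$, and all pairs of classes.

The final frame has potential $\Phi\ge(\kappa M^{-\tau})^I\,p_0\,e_0^\tau$. As $p\le1$, we also have $e^\tau\ge\Phi$. Hence
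\[
\min\{|L|,|R|\}\ge\frac e{|U|}\ge\frac{\kappa^{I/\tau}M^{-I}p_0^{1/\tau}e_0}{|U|}=\Omega\big(s^{-1-1/\tau-2\tau I}\,|U|\big).
\]
For $a\le1/2$, we have $1+1/\tau+2\tau I\le2+5/\sqrt a+\sqrt a\le7/\sqrt a$. We take for $U'$ a side whose class is at least $1.1a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Again, it suffices to prove~$(i)$. Put $s=\lceil n^\gamma\rceil$ and $a_i=1.1^i/2c$. The set $U_0=\{u:m(u)\ge a_0\}$ has at least $n/2c$ elements. We proceed as in the proof of Theorem~\ref{thm:polylog}, using Proposition~\ref{prop:increment} to pass from $a_i$ to $a_{i+1}$. We stop when Lemma~\ref{lem:greedy} finds an independent set of size $s$, or when $a_i>1/2$. Since
\[
\sum_{i\ge0}\frac7{\sqrt{a_i}}=\frac{7\sqrt{2c}}{1-1.1^{-1/2}}<220\sqrt c,
\]
every set $U_i$ has size $\Omega(n\,s^{-220\sqrt c})=\Omega(n^{0.12})$. This is at least $2s$ for large $n$, as required.

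There are at most $8\log c+1$ phases, so in total we condition on at most $66c+8\log c+1$ variables. Each phase needs at most $1600c^3+2$ further levels. Hence $k=2000c^3$ suffices.
\end{proof}

\section{The exponent $1/\log c$ vs.\ $n^\varepsilon$ colours}
\label{sec:threshold}

One might hope to improve the exponent of Theorem~\ref{thm:polylog} gradually, say to $(\log\log c)/\log c$. The next result shows that any such improvement would already give $n^\varepsilon$ colours.

\begin{prop}
\label{prop:threshold}
Let $c,t\in\N$, let $\gamma\in(0,1)$, and let $k:\N\to\N$ take values at least $2$. Suppose that, for all large $N$, every $N$-vertex graph with a $k(N)$-local distribution whose marginals are all at least $c^{-t}$ has an independent set of size at least $N^\gamma$. Then, for all large $n$, every $n$-vertex graph with a $k(\lfloor n^{2/\gamma}\rfloor)$-local distribution whose marginals are all at least $1/c$ has an independent set of size at least $n^{1-2/(\gamma t)}$.
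\end{prop}

\begin{proof}
Let $\X$ be such a graph, and let $N=\lfloor n^{2/\gamma}\rfloor$. Draw $N$ tuples from $X^t$ independently and uniformly. Form a graph $\X'$ with one vertex for each draw, joining two draws if their $i$-th entries are adjacent in $\X$ for some $i$.

Take $t$ independent copies $x^{(1)},\dots,x^{(t)}$ of the local distribution, and give the tuple $(z_1,\dots,z_t)$ the variable $\prod_ix^{(i)}_{z_i}$. This defines a $k(N)$-local distribution on $\X'$ with marginals at least $c^{-t}$. Hence $\X'$ always has an independent set of size at least $N^\gamma$, which exceeds $nt$ for large $n$.

Every independent set of $\X'$ lies in a product of $t$ independent sets of $\X$, and there are at most $2^{nt}$ such products. If all independent sets of $\X$ were smaller than $n^{1-2/(\gamma t)}$, then a draw would land in a given product with probability at most $1/N$. The probability that some product receives $nt$ draws would then be at most $2^{nt}/(nt)!<1$, a contradiction.
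\end{proof}

Suppose that part~$(i)$ of Theorem~\ref{thm:polylog} held with $\gamma=\omega(c)/\log c$ for some function $\omega(c)\to\infty$. Applying it with $c^t$ in place of $c$ gives $2/(\gamma t)=2\log c/\omega(c^t)$, which tends to $0$ as $t$ grows. The number of levels remains polylogarithmic, since $N$ is polynomial in $n$. The proof of Lemma~\ref{lem:colour} only uses distributions with all marginals equal to $1/c$. It would therefore follow that every graph accepted by sufficiently many polylogarithmic levels has chromatic number $O(n^\varepsilon)$. Whether this is true is left open.

\appendix

\section{Two standard facts}
\label{app}

\begin{lem}
\label{lem:greedy}
Let $U\subseteq X$ with $|U|\ge2s$. Either the minimum-degree greedy algorithm finds an independent set of size at least $s$ in $U$, or $e(U)\ge|U|^2/4s$.
\end{lem}

\begin{proof}
The algorithm attains Tur\'an's bound $|U|/(d+1)$, where $d=2e(U)/|U|$. If this is less than $s$, then $d>|U|/s-1\ge|U|/2s$.
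\end{proof}

\begin{lem}
\label{lem:colour}
In Theorems~\ref{thm:polylog} and~\ref{thm:const}, part~$(i)$ implies part~$(ii)$, together with the bound on the running time.
\end{lem}

\begin{proof}
Let $(\lambda_S)$ witness that $\SA^k(\X,\K_c)$ accepts. Draw a map from $\lambda_S$ and, independently, a uniformly random colour. Let $x_u$ indicate that $u$ receives this colour. This is a $k$-local distribution with all marginals equal to $1/c$, and so is its restriction to any induced subgraph.

Apply~$(i)$ repeatedly to the uncoloured vertices, using a new colour each time, until constantly many vertices remain. Reducing their number from $n'$ to $n'/2$ takes $O((n')^{1-\gamma})$ colours. These bounds form a geometric series with sum $O(n^{1-\gamma})$.
\end{proof}

\end{document}
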